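\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Top}{\mathrm{top}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title{A Constant Approximation for General Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the general scheduling problem, jobs with arbitrary release times and sizes are scheduled preemptively on one machine. Each job pays its own nondecreasing function of its completion time, and the total payment is to be minimized. The best approximation ratio known in polynomial time has been the $O(\log\log P)$ of Bansal and Pruhs, where $P$ is the maximum job size.

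We give a deterministic polynomial-time $O(1)$-approximation algorithm, with no restriction on the sizes. We also prove that the problem is APX-hard. Thus a constant ratio is achievable, and a polynomial time approximation scheme is not, unless $\mathrm{P}=\mathrm{NP}$.

The algorithm rounds the knapsack cover linear program. We use the supermodularity of its demands to split the rounding into two geometric problems. One is sparse enough for quasi-uniform sampling. The other is a problem on anchored intervals, in which we decompose a fractional cover directly into integral covers.
\end{abstract}

\section{Introduction}

This paper is about the following problem, introduced by Bansal and Pruhs~\cite{BP}.

\medskip
{\em General Scheduling Problem (GSP):}
There are $n$ jobs. Job $j$ has an integer release time $r_j\ge 0$, an integer size $p_j\ge1$, and a nondecreasing cost function $\phi_j\ge 0$. One machine must process each job for $p_j$ units of time after its release, and preemption is allowed. We seek a schedule minimizing $\sum_j\phi_j(C_j)$, where $C_j$ is the time at which $j$ completes.
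\medskip

Weighted flow time is the case $\phi_j(t)=w_j(t-r_j)$, and weighted tardiness is the case $\phi_j(t)=w_j\max(0,t-d_j)$. A hard deadline is a cost that jumps to infinity. Different jobs of one instance may have costs of different kinds.

Bansal and Pruhs gave a randomized $O(\log\log nP)$-approximation, where $P=\max_j p_j$, and sharpened the ratio to $O(\log\log P)$ in the journal version of their paper. Several special cases have been settled since. For GSP itself it has remained open whether polynomial time suffices for a constant ratio, or even for an approximation scheme (PTAS); see~\cite{ARW25}.

\subsection{Our Results}

We answer both questions. Let $T=\max_j r_j+\sum_j p_j$. We assume that each $\phi_j$ can be evaluated in polynomial time, that its finite values up to time $T$ are integers bounded by $W$, and that some schedule has finite cost.

\begin{thm}
\label{main}
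GSP has a deterministic $O(1)$-approximation algorithm with running time polynomial in $n$, $\log T$ and $\log W$. Moreover, its knapsack cover relaxation has constant integrality gap.
\end{thm}

\begin{thm}
\label{hard}
It is NP-hard to approximate GSP within any constant factor smaller than $120/119$, even if each cost function takes at most three values.
\end{thm}

To our knowledge, Theorem~\ref{main} is new even for weighted tardiness. Its constant is large, and we do not determine the best possible one. Theorem~\ref{hard} uses exponentially large sizes, written in binary, and so leaves open whether there is a PTAS for polynomially bounded sizes.

As in~\cite{BP}, we choose a deadline for each job, and view each overloaded time interval as a demand that must be covered by postponing jobs. Demands that the linear program (LP) covers with small jobs are {\em light}, and cost only a constant factor. The $\log\log P$ in~\cite{BP} comes from the remaining {\em heavy} demands, which are treated there as arbitrary points to be covered by cuboids.

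The demands of a scheduling instance are not arbitrary, because the overload of an interval is a supermodular function. To keep this structure available we round the light demands first, so that what remains is again a scheduling instance. We then show that the heavy demands are of two kinds. Those of the first kind form a sparse set system. Those of the second kind reduce to the following problem.

\medskip
{\em Definition of the Anchored Interval Cover (AIC) Problem:}
We have a finite ordered set of positions and a family $\cQ$ of intervals, that is, of nonempty sets of consecutive positions. The family is {\em union-closed}: if $Q,Q'\in\cQ$ and $Q\cup Q'$ is an interval, then $Q\cup Q'\in\cQ$. We also have a collection of items. Item $f$ has a cost $c_f\ge0$, an interval $I_f$, and an {\em anchor} $v_f\in I_f$. It {\em covers} $Q$ if $v_f\in Q\subseteq I_f$. We seek a cheap set of items covering every member of $\cQ$.

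\begin{thm}
\label{aic}
Let $N$ be a positive integer. If each member of $\cQ$ is covered by at least $12N$ items, then a cover of cost at most $\frac4N\sum_f c_f$ can be found in polynomial time.
\end{thm}

Drawn in the plane, the items of AIC are rectangles with a corner on the diagonal. Their union complexity can be quadratic, so the sampling bounds used in~\cite{BP} do not give a constant. We instead build $N$ covers simultaneously, along a tree that is balanced against the choices made so far.

\subsection{Related Results}

The closest work after~\cite{BP} is by Armbruster, Rohwedder and Wiese~\cite{ARW25}. They obtain the ratio $2+\epsilon$ for GSP, and $1+\epsilon$ for weighted tardiness, in time $2^{\mathrm{polylog}(n+P)}$ for fixed $\epsilon$. These ratios are smaller than ours, but the running time is quasi-polynomial, and only when $P$ is quasi-polynomially bounded.

For weighted flow time, Batra, Garg and Kumar~\cite{BGK} gave a constant approximation in pseudo-polynomial time. Feige, Kulkarni and Li~\cite{FKL} made the time polynomial, and there is now a PTAS~\cite{ARW23}. These algorithms depend on the form of the cost functions. For arbitrary costs and identical release times, there is a $(4+\epsilon)$-approximation~\cite{CMSV} and a quasi-polynomial time approximation scheme~\cite{AHMVW}.

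Several of our tools come from earlier work. Knapsack cover inequalities were brought to approximation algorithms by Carr et al.~\cite{CFLP}. The covering formulation and the division into light and heavy demands follow~\cite{BP,CGK}. Lemma~\ref{sample} is a variant of Varadarajan's quasi-uniform sampling~\cite{V}, which was refined by Chan et al.~\cite{CGKS}, combined with the counting argument of Clarkson and Shor~\cite{CS}. Our hardness proof draws on the APX-hardness of priority tree cover, due to Chakrabarty, Grant and K\"onemann~\cite{CGK}. The new step there is to realize such tree instances by jobs on one machine.

\medskip
{\em Organization:}
Section~\ref{sec:lp} gives the LP and turns its solution into a collection of items. Section~\ref{sec:sparse} proves the sampling lemma, and Section~\ref{sec:light} applies it to the light demands. Section~\ref{sec:heavy} covers the heavy demands, which proves Theorem~\ref{main} given Theorem~\ref{aic}. Sections~\ref{sec:aic} and~\ref{sec:hard} prove Theorems~\ref{aic} and~\ref{hard}.

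\section{The LP Formulation for GSP}
\label{sec:lp}

For each job $j$ and each $\gamma\in\{0,1,2,4,\ldots,2^{\lceil\log_2 W\rceil}\}$, take the last integer $t\in(r_j,T]$ with $\phi_j(t)\le\gamma$, if there is one. These are the {\em candidate deadlines} of $j$, and they can be found by binary search. Let $\cT$ be the set of all release times and candidate deadlines. Until the end of Section~\ref{sec:heavy}, all times range over $\cT$.

Given a vector $e$ of deadlines and times $s\le t$, the {\em excess} of $[s,t]$ is
$$D_e(s,t)=\sum_{j:\ s\le r_j,\ e_j\le t}p_j-(t-s).$$
The deadlines can be met if and only if no excess is positive, and in that case earliest deadline first meets them~\cite{Horn}. We then call $e$ {\em feasible}. Some optimal schedule has integer completion times bounded by $T$, and rounding these up to candidate deadlines at most doubles the cost. So it is enough to approximate the cheapest feasible vector of candidate deadlines.

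Let the variable $z_{jd}\ge0$ indicate that $j$ receives the candidate deadline $d$, and write $\bar z_j(t)=\sum_{d>t}z_{jd}$. The knapsack cover relaxation minimizes $\sum_{j,d}\phi_j(d)z_{jd}$, subject to $\sum_d z_{jd}=1$ for all $j$, and
\begin{equation}
\label{kc}
\sum_{j:\ s\le r_j,\ e_j\le t}\min\{p_j,D_e(s,t)\}\,\bar z_j(t)\ \ge\ D_e(s,t)
\qquad\mbox{for all $e,s,t$ with } D_e(s,t)>0 .
\end{equation}
These inequalities are valid because, of the jobs in the sum, a total size of at least $D_e(s,t)$ must finish after $t$.

Put $\beta=1/88$. Given $z$, let $e^0_j$ be the first candidate deadline $d$ of $j$ with $\bar z_j(d)\le\beta$. We need (\ref{kc}) only for $e=e^0$. As in~\cite{CFLP,CGK}, we run the ellipsoid method with a guessed bound on the cost, and check only these polynomially many inequalities at each step. This yields a vector $z$ that satisfies them and costs no more than the best feasible vector of candidate deadlines. Let $\LP$ be the cost of $z$. We will round any $z$ satisfying these inequalities at cost $O(\LP)$, which proves both parts of Theorem~\ref{main}. Since $\sum_{d\ge e^0_j}z_{jd}\ge\beta$, the vector $e^0$ costs at most $\LP/\beta$.

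\medskip
{\em Items:}
Put $k=48n$ and $\nu_j(t)=\lfloor k\bar z_j(t)/\beta\rfloor$. For each job $j$ and each $i=1,\ldots,\nu_j(e^0_j)$, create an {\em item} $f$ of $j$. Its deadline $d_f$ is the first time $d$ with $\nu_j(d)<i$, and its cost is $c_f=\phi_j(d_f)$. We write $r_f$, $p_f$ and $e_f$ for the release time, size and current deadline of its job, where initially $e=e^0$. To {\em buy} $f$ is to raise the deadline of its job to $\max(e_f,d_f)$, which costs at most $c_f$.

Each job has at most $k$ items. For every $t$, at most $k\bar z_j(t)/\beta$ items of $j$ have $d_f>t$. As $\phi_j$ is nondecreasing, the set $\cF$ of all items satisfies
\begin{equation}
\label{total}
c(\cF)/k\le \LP/\beta .
\end{equation}
We say that $f$ is {\em active} at time $t$ if $e_f\le t<d_f$. It {\em relieves} $[s,t]$ if it is active at $t$ and $r_f\ge s$. Buying a set of items lowers the excess of $[s,t]$ by the total size of the jobs that have a bought item relieving $[s,t]$.

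For $t\ge e_j^0$, exactly $\nu_j(t)$ items of $j$ are active at $t$. So if $\Delta=D_{e^0}(s,t)>0$, then (\ref{kc}) gives
\begin{equation}
\label{kcitems}
\sum_{f\ \mathrm{relieves}\ [s,t]}\min\{p_f,\Delta\}\ \ge\ (k/\beta-n)\Delta\ \ge\ 87k\Delta .
\end{equation}

\section{Hitting Sparse Families}
\label{sec:sparse}

This section proves the form of quasi-uniform sampling that we will use twice. Suppose we have a list of {\em ranges} $S\subseteq\cF$, each with an {\em envelope} $S^+\supseteq S$. A pair of distinct items $\{g,h\}$ is {\em exposed} in a set $V\subseteq\cF$ if some range has $S\cap V=S^+\cap V=\{g,h\}$.

\begin{lemma}
\label{sample}
Suppose that every range has $|S|\ge k/16$ and $|S^+|\le 2k$. Suppose also that for every $V\subseteq\cF$ there are at most $(|V|+1)^5$ distinct sets $S\cap V$, and at most $9|V|$ exposed pairs. Then a set of items that meets every range and costs $O(c(\cF)/k)=O(\LP)$ can be found in deterministic polynomial time.
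\end{lemma}
\begin{proof}
Join two items by an edge if they lie in a common range. Take any $U\subseteq\cF$, and form $V$ by keeping each item of $U$ independently with probability $1/(2k)$. An edge inside $U$ is exposed in $V$ with probability at least $(2k)^{-2}(1-\frac1{2k})^{2k-2}\ge (2k)^{-2}/3$. The expected number of exposed pairs is at most $9|U|/(2k)$. Hence $U$ spans at most $54k|U|$ edges. By repeatedly removing an item of least degree, we order $\cF$ so that each item has at most $108k$ later neighbors. Let $M(g)$ consist of $g$ and its later neighbors.

Put $a_0=k/16$ and $A_0=109k$. As long as $a_i\ge16$, put
$$a_{i+1}=(a_i-a_i^{3/4})/2,\qquad A_{i+1}=(A_i+a_i^{3/4})/2 .$$
The $a_i$ decrease geometrically, so $\prod_i(1-a_i^{-1/4})=\Omega(1)$ and $a_i=\Theta(k/2^i)$. As $a_i+A_i$ halves in each step, $A_i=O(a_i)$.

We construct sets $\cF=U_0\supseteq U_1\supseteq\cdots$ and output some items along the way. We maintain two invariants: every range not yet met by the output has at least $a_i$ items in $U_i$, and $|M(g)\cap U_i|\le A_i$ for every $g\in U_i$.

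Given $U_i$ with $a_i\ge16$, choose $R\subseteq U_i$ by $32$-wise independent fair coins. Call $g\in U_i$ {\em forced} if $|M(g)\cap R|>A_{i+1}$, or if some set $S\cap M(g)\cap U_i$ of size at least $a_i$ has fewer than $a_{i+1}$ items in $R$. This involves $O(a_i^5)$ sets of size $O(a_i)$. For $g$ to be forced, the number of items that one of these sets has in $R$ must be more than $a_i^{3/4}/2$ from its mean. By the $32$nd moment, this has probability $O(a_i^{16}/a_i^{24})$ for each set. So $g$ is forced with probability $O(a_i^{-3})$. Writing $F$ for the set of forced items, some outcome therefore has
$$c(R)+a_i^2\,c(F)\le\left(\tfrac12+O(1/a_i)\right)c(U_i).$$
We find one by searching a sample space of polynomial size. We output $F$ and put $U_{i+1}=R\setminus F$.

The second invariant clearly persists. For the first, let $S$ be a range that is still not met, and let $g$ be the first item of $S\cap U_i$. Then $g$ is not forced and $S\cap U_i\subseteq M(g)$. Thus $S$ has at least $a_{i+1}$ items in $R$, and none of them is in $F$.

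When $a_i$ drops below $16$ it is still positive, so outputting $U_i$ meets all remaining ranges. For every $i$ we have $c(U_i)=O(2^{-i}c(\cF))=O(a_i\,c(\cF)/k)$. The last set thus costs $O(c(\cF)/k)$, and the forced items cost $\sum_i O(c(\cF)/(ka_i))=O(c(\cF)/k)$.
\end{proof}

\section{Covering Light Intervals}
\label{sec:light}

We now buy items so that every interval that remains overloaded is relieved by many large items.

\begin{lemma}
\label{light}
In polynomial time we can buy items of cost $O(\LP)$ so that the following holds for the new deadlines $e$. Every $[s,t]$ with $D_e(s,t)>0$ is relieved by at least $3k$ items of size at least $10D_e(s,t)$.
\end{lemma}
\begin{proof}
An item has {\em class} $i$ if its size is in $[2^i,2^{i+1})$. Order the items by class, then by release time, keeping the items of each job together. For each time $t$, let every $k$ consecutive items among those active at $t$ form a range, and let $S^+=S$. A range is cut out by two thresholds in this order, one threshold on $e_f$ and one on $d_f$. So there are at most $(|V|+1)^4$ sets $S\cap V$. An exposed pair is at some time consecutive among the active items of $V$. As time advances, an item that becomes active creates at most two consecutive pairs, and an item that expires creates at most one. Thus Lemma~\ref{sample} applies, and we buy the set that it returns.

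Suppose that $[s,t]$ still has positive excess, and let $\Delta=D_{e^0}(s,t)\ge D_e(s,t)$. Let $n_i$ items of class $i$ relieve $[s,t]$ before the purchase. They are consecutive among the items active at $t$. Cut them into runs of length $2k$, ignoring a remainder. We bought an item in the first half of each run, and these items belong to distinct jobs. The excess fell by less than $\Delta$, so $\sum_i\lfloor n_i/(2k)\rfloor2^i<\Delta$. The contribution to (\ref{kcitems}) of the items of size below $10\Delta$ is therefore at most
$$\sum_{i:\ 2^i<10\Delta}n_i2^{i+1}\ \le\ 4k\sum_{i:\ 2^i<10\Delta}\left(\lfloor n_i/(2k)\rfloor+1\right)2^i\ <\ 4k(\Delta+20\Delta)=84k\Delta .$$
So at least $3k$ items of size at least $10\Delta$ relieved $[s,t]$. None of their jobs was postponed past $t$, since that would have removed the whole excess. Hence they still relieve $[s,t]$.
\end{proof}

\section{Covering Heavy Intervals}
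\label{sec:heavy}

In this section we remove the remaining excess at cost $O(\LP)$. Throughout, $e$ is the vector produced by Lemma~\ref{light}, and $D=D_e$. We put $q_f=p_f/10$, and fix a total order on the items that refines the order by size. The words ``larger'' and ``smaller'' refer to this order.

\subsection{Critical Intervals}

Define the {\em height} of $x$ at time $t$, and the {\em gap} from $x$ to $y$, by
$$H_t(x)=\sum_{j:\ r_j<x,\ e_j\le t}p_j-x,\qquad G_t(x,y)=H_t(y)-H_t(x).$$
Gaps are additive, and $D(s,t)=G_t(s,t)$. We use the supermodularity of $D$ in the following form, often without comment.

\begin{quote}
If $x\le y$, then $G_t(x,y)$ is nondecreasing in $t$. Each job with $x\le r_j<y$ raises it by $p_j$ at time $e_j$.
\end{quote}

Call $Y=[y,t]$ {\em critical} if $y<t$ and $G_t(y,u)>0$ for all $u\in(y,t]$. These gaps then stay positive at all later times. For critical $Y$ and $x\le y$, put
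$$\Gamma(x,Y)=\min_{u\in(y,t]}G_t(x,u),\qquad \ell(Y)=\Gamma(y,Y).$$
Note that $G_t(x,y)<\Gamma(x,Y)\le D(x,t)$.

Fix $t$ and move $s$ to the left, starting from $t$. The quantity $\max_{s\le u\le t}D(u,t)$ starts at $0$. It grows by $\ell([s,t])$ when $[s,t]$ is critical, and is otherwise unchanged. Hence
\begin{equation}
\label{layers}
D(s,t)\le\sum_{y\ge s}\ell([y,t])
\qquad\mbox{and}\qquad
\sum_{u\le y\le u'}\ell([y,t])=\Gamma(u,[u',t]).
\end{equation}
Both sums are over critical intervals, and in the second $[u,t]$ and $[u',t]$ are critical with $u\le u'$. One may picture the excess at time $t$ as a stack, with one layer of thickness $\ell(Y)$ for each critical $Y$ that ends at $t$.

For critical $Y=[y,t]$, let $\Top(Y)$ be the set of the $k$ largest items that relieve $Y$, and let $\pi(Y)$ be the least $q_f$ among them. By Lemma~\ref{light}, these items exist and $D(y,t)\le\pi(Y)$. The next lemma extends this inequality to unions.

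\begin{lemma}
\label{union}
Suppose that the real interval $[s,t]$ is the union of critical intervals $Y_1,\ldots,Y_h$, where $h\le3$. Then:
\begin{enumerate}
\item[(a)] $[s,t]$ is critical;
\item[(b)] every item $f$ that relieves $[s,t]$ and has $q_f\ge D(s,t)$ relieves some $Y_i$;
\item[(c)] $D(s,t)\le\max_i\pi(Y_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
After dropping redundant intervals, we have $Y_i=[s_i,t_i]$ with $s=s_1<\cdots<s_h$, with $t_1<\cdots<t_h=t$, and with $s_{i+1}\le t_i$. Given $u\in(s,t]$, let $i$ be the last index with $s_i<u$. Then $G_t(s,u)$ is the sum of the positive gaps $G_t(s_1,s_2),\ldots,G_t(s_{i-1},s_i),G_t(s_i,u)$. This proves (a).

For (b), let $i$ be the last index with $s_i\le r_f$. If $e_f\le t_i$, then $f$ relieves $Y_i$. Otherwise $i<h$, and the job of $f$ raises the gap from $s_i$ to $s_{i+1}$ between the times $t_i$ and $t$. Then $D(s,t)\ge G_t(s_i,s_{i+1})>p_f$, a contradiction.

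By Lemma~\ref{light} there are $3k$ items as in (b). Some $Y_i$ is relieved by $k$ of them, which gives (c).
\end{proof}

The next definitions describe a gap that is too high for the items relieving some critical interval $X$. By Lemma~\ref{union}, a later interval that starts above such a gap must draw on items that $X$ did not have. We will use this to move its left end forward.

\medskip
{\em Undercutting:}
A critical $X=[x,\rho]$ {\em undercuts} a critical $Y=[y,t]$ if $x\le y\le\rho\le t$ and $\Gamma(x,Y)>\pi(X)$. Let $\rho(Y)$ be the largest right end of an interval that undercuts $Y$, and let $\rho(Y)=y$ if there is none. We have $\rho(Y)<t$, since $\rho=t$ would give $\Gamma(x,Y)\le D(x,t)\le\pi(X)$.

\medskip
{\em Thin sets:}
A set $I$ of consecutive points of $\cT$ is {\em thin at time $\tau$} if some critical $X=[x,\rho]\supseteq I$ with $\rho\le\tau$ has $G_\tau(x,u)>\pi(X)$ for all $u\in I$. We call $X$ a {\em witness}. A thin set stays thin at later times. If $Y=[y,t]$ has $\rho(Y)>y$, then $(y,\rho(Y)]$ is thin at time $t$.

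\medskip
{\em Regular items:}
An item $f\in\Top(Y)$ is {\em old} for $Y$ if $e_f\le\rho(Y)$. It is {\em lasting} for $Y$ if $Y$ is thin at some time $\tau<d_f$. If it is neither, it is {\em regular} for $Y$. We call $Y$ {\em irregular} if at least $k/2$ items are old or lasting for $Y$.

\subsection{Irregular Intervals}

\begin{lemma}
\label{irregular}
In polynomial time we can find a set $Z$ of items, of cost $O(\LP)$, that meets $\Top(Y)$ for every irregular $Y$.
\end{lemma}
\begin{proof}
We maintain a partition of $\cT$ into {\em blocks} of consecutive points, starting from singletons. At each time $\tau$, in increasing order, we merge two adjacent blocks whose union is thin at $\tau$, for as long as this is possible. Let $\cB_\tau$ be the resulting partition. Each of its blocks is a singleton or is thin at $\tau$. A set that is thin at $\tau$ cannot contain two adjacent blocks of $\cB_\tau$, so it meets at most three blocks.

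\smallskip
{\em The ranges.}
Let $Y=[y,t]$ be irregular. If at least $k/4$ items are old for $Y$, put $\tau=t$. These items are released in $[y,\rho(Y)]$, which meets at most four blocks of $\cB_\tau$. Otherwise at least $k/4$ items are lasting for $Y$, and we let $\tau\ge t$ be the first time at which $Y$ is thin. These items are released in $Y$, which meets at most three blocks of $\cB_\tau$. In both cases there is a block $B\in\cB_\tau$ such that
$$S=\{f\in\Top(Y):\ r_f\in B,\ d_f>\tau\}$$
has at least $k/16$ items. This is the range of $Y$. It is cut out by two thresholds on $r_f$, and one each on $e_f$, on $d_f$ and in the size order. So the ranges have at most $(|V|+1)^5$ intersections with any $V$.

\smallskip
{\em The envelopes.}
If the block of $\cB_t$ that contains $y$ is a singleton, put $S^+=\Top(Y)$. Otherwise let $X=[x,\rho]$ be a witness that this block is thin at $t$, and put $S^+=\Top(Y)\cup\Top(X)$. We claim:

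\begin{quote}
$(*)$ If $h\in\Top(Y)$, and $g$ is a larger item that is active at $t$ and released in the same block of $\cB_t$ as $h$, then $g\in S^+$.
\end{quote}

If $r_g\ge y$, then $g\in\Top(Y)$. Otherwise $r_g<y\le r_h$, so this block contains $y$ and is not a singleton. We have $X\cup Y=[x,t]$ and $\pi(X)<G_t(x,y)<D(x,t)$. By Lemma~\ref{union}(c), $D(x,t)\le\pi(Y)\le q_g$. As $g$ relieves $[x,t]$ but not $Y$, it relieves $X$ by Lemma~\ref{union}(b). Since $q_g>\pi(X)$, it lies in $\Top(X)$. This proves $(*)$.

\smallskip
{\em The exposed pairs.}
Fix $V\subseteq\cF$, and sweep through time. An {\em event} occurs when an item of $V$ becomes active, when an item of $V$ expires, or when two blocks merge that both contain release times of items of $V$. Simultaneous events are processed one by one. An event ends the current {\em phase} of each block involved, and begins one new phase; here an item belongs to the block in which it is released. Other merges do not interrupt a phase. There are at most $3|V|$ phases, and during a phase the active items of $V$ in the block do not change. When we speak of time $t$, all events at $t$ have been processed.

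Let $\{h,f\}$ be exposed by the range of $Y=[y,t]$, with $h$ smaller than $f$. Charge it to the phase of the block of $h$ at time $t$. By $(*)$, no active item of $V$ in this block is larger than $h$, except possibly $f$. If $f$ is in the block, then $h$ and $f$ are its two largest active items from $V$. Each phase is charged for at most one such pair. If $f$ is not in the block, then $h$ is its largest active item from $V$. Moreover $h$ and $f$ share a block at the time $\tau<d_f$ in the definition of the range, so the phase ends before $d_f$.

Suppose that one phase is charged for three pairs $\{h,f_i\}$ of the second kind. Let them come from $Y_i=[y_i,t_i]$, with $t_1\le t_2\le t_3$. Every $f_i$ has $d_{f_i}>t_3$. For $i\ne i'$, the item $f_i$ does not relieve $Y_{i'}$, since it is larger than $h$ and would then lie in $\Top(Y_{i'})$. Now $f_1$ is active at $t_2$, and $f_2$ is active at $t_3$. Therefore
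$$y_1\le r_{f_1}<y_2\le r_{f_2}<y_3\le r_h<t_1 .$$
Since $f_2$ does not relieve $Y_1$, we have $t_1<e_{f_2}\le t_3$. Hence
$$D(y_1,t_3)>G_{t_3}(y_1,y_3)\ge G_{t_1}(y_1,y_3)+p_{f_2}>q_h\ge\max\{\pi(Y_1),\pi(Y_3)\},$$
contrary to Lemma~\ref{union}(c). So each phase is charged for at most three pairs in all. At most $9|V|$ pairs are exposed, and Lemma~\ref{sample} gives $Z$.
\end{proof}

\subsection{The Reduction to AIC}

We will buy $Z$ together with a set $Z'$ obtained from AIC. A job may have items in both sets, so each set gets credit for only half of its size. Split each job into two halves, and raise the deadline of one half as buying $Z$ would. Let $D'$, $G'$ and $\ell'$ refer to this instance. Thus $D(s,t)-D'(s,t)$ is half the total size of the jobs that have an item of $Z$ relieving $[s,t]$. All other notation still refers to $e$.

Call an interval {\em live} if it is critical for $G'$. We have $G'_t(x,y)\le G_t(x,y)$ for $x\le y$. So a live $Y$ is critical, and $\ell'(Y)\le\ell(Y)$. A live $Y$ is not irregular, because half the size of any item of $\Top(Y)$ exceeds the excess of $Y$.

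\medskip
{\em Definition of the AIC Instance:}
The positions are the points of $\cT$, and
$$\cQ=\{(\rho,t]:\ \mbox{some live $Y=[y,t]$ has } y\le\rho\le\rho(Y)\}.$$
We keep each item $f$ that is regular for some critical interval, at its cost $c_f$. Among the intervals for which $f$ is regular, choose
\begin{itemize}
\item $L_f$ with the smallest left end, which we call $a_f$;
\item $R_f$ with the largest right end, which we call $b_f$;
\item $Y_f=[y_f,t_f]$ with the smallest right end.
\end{itemize}
All three contain $[r_f,e_f]$ and have $\pi\le q_f$. Also $Y_f\subseteq L_f$ and $b_f<d_f$. The interval of $f$ is $I_f=(a_f,b_f]$. Its anchor $v_f$ is the first point of $(r_f,t_f]$ with
\begin{equation}
\label{anchor}
G_{t_f}(y_f,v_f)\le q_f .
\end{equation}
Such a point exists, since $G_{t_f}(y_f,t_f)=D(y_f,t_f)\le q_f$.
\medskip

We first check that Theorem~\ref{aic} applies (Lemmas~\ref{closed} and~\ref{covers}), and then that any cover removes the excess $D'$ (Lemmas~\ref{safe} and~\ref{feasible}).

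\begin{lemma}
\label{closed}
The family $\cQ$ is union-closed.
\end{lemma}
\begin{proof}
Let $(\rho_1,t_1]$ and $(\rho_2,t_2]$ come from live intervals $Y_1=[y_1,t_1]$ and $Y_2=[y_2,t_2]$. We may assume that $\rho_1<\rho_2\le t_1<t_2$. If $y_2\le\rho_1$, then $Y_2$ shows that $(\rho_1,t_2]\in\cQ$.

Otherwise $y_1<y_2\le t_1$. The proof of Lemma~\ref{union}(a) is valid for any instance, so $Y=[y_1,t_2]$ is live. Let $x\le y_1$. As $Y_2$ is critical, the minimum that defines $\Gamma(x,Y)$ is attained in $(y_1,y_2]\subseteq(y_1,t_1]$. Hence $\Gamma(x,Y)\ge\Gamma(x,Y_1)$. Every interval that undercuts $Y_1$ thus undercuts $Y$. So $y_1\le\rho_1\le\rho(Y)$, and $(\rho_1,t_2]\in\cQ$.
\end{proof}

Say that a point $w$ is {\em near} $f$ if $G_\tau(w,y_f)\le2q_f$ for all $\tau\in[t_f,b_f]$.

\begin{lemma}
\label{near}
\begin{enumerate}
\item[(a)] If $w\in[a_f,t_f]$, then $G_\tau(w,y_f)\le q_f$ for all $\tau\in[t_f,b_f]$. In particular $w$ is near $f$.
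\item[(b)] Let $X=[x,\rho]$ be critical, with $x\le w<a_f\le\rho\le b_f$. If $\pi(X)\le q_f$, or if $\pi(X)<G_{b_f}(x,a_f)$, then $w$ is near $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $b=b_f$. We have $G_b(a_f,y_f)\le q_f$. Otherwise every $u\in Y_f$ would satisfy $G_b(a_f,u)\ge G_b(a_f,y_f)>\pi(L_f)$. Then $L_f$ would be a witness that $Y_f$ is thin at time $b<d_f$, whereas $f$ is not lasting for $Y_f$.

(a) If $w\ge y_f$, then $G_\tau(w,y_f)\le0$ because $Y_f$ is critical. If $w<y_f$, then $G_\tau(w,y_f)\le G_b(w,y_f)\le G_b(a_f,y_f)$ because $L_f$ is critical.

(b) Apply Lemma~\ref{union} to $L_f\cup R_f=[a_f,b]$ and to $X\cup L_f\cup R_f=[x,b]$. This gives
$$G_b(x,a_f)<D(x,b)\le\max\{\pi(X),q_f\}.$$
Under either hypothesis it follows that $G_b(x,a_f)\le q_f$. As $X$ is critical, $G_b(x,w)\ge0$. So $G_\tau(w,y_f)\le G_b(w,y_f)\le G_b(x,a_f)+G_b(a_f,y_f)\le2q_f$.
\end{proof}

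\begin{lemma}
\label{covers}
If $f$ is regular for $Y=[y,t]$ and $y\le\rho\le\rho(Y)$, then $f$ covers $(\rho,t]$. Hence each member of $\cQ$ is covered by at least $k/2$ items.
\end{lemma}
\begin{proof}
We have $a_f\le y$ and $v_f\le t_f\le t\le b_f$. It remains to show that $\rho(Y)<v_f$. Suppose not. Then $\rho(Y)>r_f\ge y$, so some $X=[x,\rho(Y)]$ undercuts $Y$. Since $f$ is not old, $\rho(Y)<e_f\le t_f$. Since $x\le r_f<v_f\le\rho(Y)$, we get
$$G_{t_f}(x,v_f)\ge G_{\rho(Y)}(x,v_f)+p_f>p_f .$$
On the other hand $\pi(X)<\Gamma(x,Y)\le D(x,t)$, so Lemma~\ref{union}(c) gives $D(x,t)\le\pi(Y)\le q_f$. Hence $G_{t_f}(x,y)\le G_t(x,y)\le q_f$. With Lemma~\ref{near}(a) and (\ref{anchor}),
$$G_{t_f}(x,v_f)=G_{t_f}(x,y)+G_{t_f}(y,y_f)+G_{t_f}(y_f,v_f)\le3q_f<p_f ,$$
a contradiction.
\end{proof}

\begin{lemma}
\label{safe}
Let $U=[u,t]$ be critical, and let $f$ cover $(\rho(U),t]$. Then $u$ is near $f$, and $f$ relieves $U$. Moreover $\Gamma(w,U)\le3q_f$ for every $w\le u$ that is near $f$.
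\end{lemma}
\begin{proof}
We have $\max\{u,a_f\}\le\rho(U)<v_f\le t\le b_f$. If $u\ge a_f$, then $u$ is near $f$ by Lemma~\ref{near}(a). Otherwise some $X=[x,\rho(U)]$ undercuts $U$, and $a_f\in(u,t]$. So $\pi(X)<\Gamma(x,U)\le G_{b_f}(x,a_f)$, and Lemma~\ref{near}(b) applies.

Let $w\le u$ be near $f$. As $t<d_f$, we must show that $u\le r_f$, that $e_f\le t$, and that $\Gamma(w,U)\le3q_f$. Since $u<v_f$, the choice of $v_f$ shows that
\begin{equation}
\label{first}
G_{t_f}(y_f,u)\le q_f\quad\mbox{implies}\quad u\le r_f .
\end{equation}

{\em Case 1: $t<t_f$.} Since $v_f\in(u,t]$, nearness and (\ref{anchor}) give
$$\Gamma(w,U)\le G_t(w,v_f)\le G_{t_f}(w,v_f)\le3q_f .$$
With $w=u$ we obtain $0<G_t(u,v_f)\le G_{t_f}(u,v_f)\le3q_f$. So $G_{t_f}(y_f,u)<G_{t_f}(y_f,v_f)\le q_f$, and $u\le r_f$ by (\ref{first}). The gap from $u$ to $v_f$ grows by less than $p_f$ between $t$ and $t_f$. As $u\le r_f<v_f$ and $e_f\le t_f$, this forces $e_f\le t$.

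{\em Case 2: $t\ge t_f$ and $u<y_f$.} Here $e_f\le t$ and $u\le r_f$ are immediate, and $\Gamma(w,U)\le G_t(w,y_f)\le2q_f$.

{\em Case 3: $t\ge t_f$ and $u\ge y_f$.} Again $e_f\le t$. We have $y_f\le u\le\rho(U)<t_f\le t$, so $Y_f$ does not undercut $U$, and thus $\Gamma(y_f,U)\le\pi(Y_f)\le q_f$. Hence $G_{t_f}(y_f,u)\le G_t(y_f,u)\le q_f$, and $u\le r_f$ by (\ref{first}). Finally $\Gamma(w,U)=G_t(w,y_f)+\Gamma(y_f,U)\le3q_f$.
\end{proof}

\begin{lemma}
\label{feasible}
If $Z'$ covers $\cQ$, then buying $Z\cup Z'$ makes the deadlines feasible.
\end{lemma}
\begin{proof}
Fix $t$. Assign each live $U=[u,t]$ to an item of $Z'$ that covers $(\rho(U),t]$. By Lemma~\ref{safe}, this item relieves $U$. We claim that the intervals assigned to the items of any one job $j$ have total thickness $\sum\ell(U)\le p_j/2$.

Among these intervals, let $U=[u,t]$ and $U'=[u',t]$ have the smallest and the largest left end. Let them be assigned to $f$ and $f'$, and put $q=p_j/10$. Then $u\le u'\le r_j$, and $u$ is near $f$. By (\ref{layers}) it suffices to show that $\Gamma(u,U')\le5q$.

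If $t<t_f$, we use $v_f\in(u',t]$ to get $\Gamma(u,U')\le G_t(u,v_f)\le G_{t_f}(u,v_f)\le3q$. If $t\ge t_f$ and $u'<y_f$, then $\Gamma(u,U')\le G_t(u,y_f)\le2q$. In the remaining case, $t\ge t_f$ and $y_f\le u'$. We check that $y_f$ is near $f'$. If $y_f\ge a_{f'}$, this is Lemma~\ref{near}(a), as $y_f\le r_j<t_{f'}$. Otherwise it is Lemma~\ref{near}(b) with $X=Y_f$, as $a_{f'}\le r_j<t_f\le t\le b_{f'}$ and $\pi(Y_f)\le q$. Lemma~\ref{safe}, applied to $U'$ and $f'$, now gives
$$\Gamma(u,U')=G_t(u,y_f)+\Gamma(y_f,U')\le2q+3q .$$
This proves the claim.

Now take any $s\le t$. By (\ref{layers}) for $D'$, and since $\ell'\le\ell$, the excess $D'(s,t)$ is at most the total thickness of the live $[u,t]$ with $u\ge s$. Each of these is assigned to an item that relieves $[s,t]$. So $D'(s,t)$ is at most half the total size of the jobs that have an item of $Z'$ relieving $[s,t]$. By the definition of $D'$, it follows that $D(s,t)$ is at most the total size of the jobs that have an item of $Z\cup Z'$ relieving $[s,t]$.
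\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{closed} and~\ref{covers}, Theorem~\ref{aic} applies with $N=k/24$. It returns a cover $Z'$ of cost at most $96\,c(\cF)/k$, which is $O(\LP)$ by (\ref{total}). Start from $e^0$, and buy the items of Lemma~\ref{light}, of $Z$ and of $Z'$. The total cost is $O(\LP)$, and the deadlines are feasible by Lemma~\ref{feasible}. There are at most $nk$ items and $|\cT|^2$ intervals, so every step takes polynomial time.
\end{proof}

\section{Covering with Anchored Intervals}
\label{sec:aic}

In this section we prove Theorem~\ref{aic}. Let the positions be $1,\ldots,M$. The case $M=1$ is trivial, so let $M\ge2$.

We may assume that $\cQ$ contains all intervals. Indeed, let $J\notin\cQ$ be an interval. Since $\cQ$ is union-closed, some $v\in J$ lies in no member of $\cQ$ that is contained in $J$. Add $12N$ items of cost zero with interval $J$ and anchor $v$. They cover $J$, and they cover no original member of $\cQ$, so they can be discarded at the end.

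A cheapest cover of all intervals is found by the dynamic program
$$F([s,t])=\min_{f\ \mathrm{covers}\ [s,t]}\big\{c_f+F([s,v_f-1])+F([v_f+1,t])\big\},\qquad F(\emptyset)=0 .$$
This is correct because an item covering $[s,t]$ covers each subinterval that contains its anchor, while the subintervals on the two sides of the anchor are covered by disjoint sets of items. It remains to show that a cheap cover exists, which follows by averaging from the next lemma.

\begin{lemma}
If every interval is covered by at least $12N$ items, then there are $N$ covers of all intervals such that each item belongs to at most four of them.
\end{lemma}
\begin{proof}
We refer to the $N$ covers as {\em colors}. We build them from the top down along a binary tree of intervals, called {\em cells}. The root is $[1,M]$ and the leaves are single positions. We first describe what is required when a cell $[\alpha,\omega]$ is split into a left cell $A=[\alpha,m-1]$ and a right cell $B=[m,\omega]$. The rule for choosing $m$ comes afterwards.

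\smallskip
{\em Serving positions.}
For $t\in B$, let $\sigma(t)$ be the smallest $s\in[\alpha,m]$ such that fewer than $6N$ items anchored in $A$ cover $[s,t]$. The value $s=m$ always qualifies, and $\sigma$ is nonincreasing. For $s\in A$, let $\theta(s)$ be the largest $t\in B$ with $\sigma(t)>s$, or $m-1$ if there is none. This function is also nonincreasing.

An item {\em serves $t$ in $B$} if it is anchored in $B$ and covers $[\sigma(t),t]$. It {\em serves $s$ in $A$} if it is anchored in $A$ and covers $[s,\theta(s)]$. By construction, each position of either cell is served by at least $6N$ items. By monotonicity, the positions that an item serves in $B$, if any, form an interval that begins at its anchor. In $A$ they form an interval that ends at its anchor.

It suffices that each color serve every position in every cell other than the root. To see this, take an interval $[s,t]$. If $s=t$, it is covered by an item that serves $s$ in its leaf. Otherwise consider the split that has $s\in A$ and $t\in B$. If $s\ge\sigma(t)$, an item serving $t$ in $B$ covers $[s,t]$. If not, then $t\le\theta(s)$, and an item serving $s$ in $A$ covers $[s,t]$.

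\smallskip
{\em The construction.}
We describe the treatment of a right cell $B$. By an {\em ancestor} we mean a proper ancestor that is also a right cell. Left cells are treated by the mirror image of this procedure, with a separate record of which items are available.

Call an item {\em fresh} at $B$ if it is anchored in $B$ and the left end of its interval is in $(\alpha,m]$. These sets $(\alpha,m]$ are disjoint for the right cells on a path from the root, so an item is fresh at no more than one right cell. An item is {\em available} at $B$ unless it has already been given to a color at $B$, or at an ancestor where it was not fresh.

Take the colors in turn. For the current color, let $z$ be the first position of $B$ that is the anchor of an item given to this color at an ancestor. If there is none, let $z=\omega+1$. Give the color an inclusion-minimal set of available items that serves all of $[m,z-1]$ in $B$. We call this set a {\em chain}. All its anchors are smaller than $z$. If $m<z\le\omega$, place a {\em mark} between $z-1$ and $z$.

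A mark is {\em inside} a cell if both neighboring positions are in the cell. Once all colors have been treated, split the cell at a median of all marks inside it, whether they come from left or right cells. If there are none, split anywhere. A cell that begins with at most $N$ marks inside it ends with at most $2N$, and passes at most $N$ to each child. So every cell begins with at most $N$ marks inside it.

An item is given at right cells at most once as a fresh item and at most once otherwise. The same holds for left cells, so it goes to at most four colors. Two things remain to be checked.

\smallskip
{\em The chains exist.}
Let $t\in B$. We show that fewer than $6N$ of the items that serve $t$ in $B$ are unavailable. Each such item is anchored in $[m,t]$. It belongs to a chain at $B$, or to a chain at an ancestor where it was not fresh. In the second case its interval extends leftward at least to the beginning of that ancestor's parent, so it serves $t$ in the ancestor too. Among three intervals with a common point, one is contained in the union of the others. By minimality, each chain therefore accounts for at most two of these items.

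There are at most $N-1$ earlier chains at $B$. Consider now the chains at ancestors that have an anchor in $[m,t]$, and set aside the highest one of each color. Any other such chain has $z\le t$, because of the highest chain of its color. It also has $z>m$, because of its own anchor. So it placed a mark inside $B$. Thus there are at most $N+N$ such chains at ancestors. In all, at most $2(3N-1)<6N$ of the items are unavailable.

\smallskip
{\em Every position is served.}
Fix a color. We prove the following by induction on the depth of $B$:

\begin{quote}
Each $t\in B$ is served in $B$ by an item of this color. If $g$ is in the color's chain at $B$ and $v_g\le t$, this item can be chosen with its anchor in $[v_g,t]$.
\end{quote}

Suppose first that $t\ge z$. Apply the induction hypothesis to the ancestor whose chain has an item anchored at $z$. We get an item anchored in $[z,t]$ that serves $t$ in that ancestor. Its interval extends leftward at least to the beginning of the ancestor, hence to $\alpha$. So it serves $t$ in $B$ as well, and its anchor is at least $z>v_g$.

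If $t<z$, some item $h$ of the chain serves $t$. If $v_h\ge v_g$ we take $h$. If $v_h<v_g$, then $g$ itself serves $t$, for otherwise $h$ would serve every position that $g$ serves, contrary to minimality.
\end{proof}

\section{Hardness of Approximation}
\label{sec:hard}

In this section we prove Theorem~\ref{hard}. We use H\aa stad's theorem~\cite{Hastad} that, for any constant $\gamma>16/17$, it is NP-hard to find a cut in a graph of at least $\gamma$ times the maximum size.

\medskip
{\em Definition of the Reduction from Max-Cut:}
Take a graph with edges $1,\ldots,m$ and no isolated vertices. We lay out a laminar family $\cL$ of time intervals, each with a demand $\delta(L)$. It contains nested intervals $E_1\supset\cdots\supset E_m$, with $\delta(E_i)=3^i$. For each vertex $u$ and each edge $i$ at $u$, it contains an interval $V_{u,i}\subset E_m$ with $\delta(V_{u,i})=3^i$. The intervals of one vertex are nested, with $V_{u,i}\subset V_{u,i'}$ for $i<i'$. Those of different vertices are disjoint.

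An {\em optional} job has an early deadline, a late deadline and a weight. It costs nothing if it meets its early deadline, its weight if it meets only its late deadline, and $8m$ otherwise. Its {\em window} runs from its release to its early deadline. There are two kinds of optional jobs.
\begin{itemize}
\item Job $(u,i)$, for each edge $i$ at $u$, has size $3^i$ and weight $2$. Its window lies in $V_{u,i}$ and is disjoint from the smaller intervals of $u$. Its late deadline comes just after the end of $E_i$.
\item Job $u$, for each vertex $u$, has size $3^m$ and weight $\deg(u)$. Its window lies in the smallest interval of $u$. Its late deadline comes just after the end of the largest interval of $u$.
\end{itemize}
Here ``just after'' means before the next endpoint of a member of $\cL$. Let $K$ be one more than the sum of all demands and all sizes of optional jobs. Put the endpoints, release times and deadlines, in an order consistent with the description above, at the distinct times $K,2K,3K,\ldots$

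Finally, each $L\in\cL$ gets a {\em filler} job with window $L$. It costs nothing if it completes within $L$, and $8m$ otherwise. Working from the inside out, we choose its size so that the jobs with windows inside $L$ have total size exactly $|L|+\delta(L)$. This size is positive, because the children of $L$ in $\cL$ leave a length of at least $K$ uncovered. All numbers have $O(m)$ bits.
\medskip

To {\em postpone} an optional job is to give it its late deadline. Every other job has the end of its window as its deadline.

\begin{lemma}
\label{gadget}
A set of postponed jobs gives feasible deadlines if and only if (i) for every edge $i=uv$ it contains $(u,i)$ or $(v,i)$, and (ii) for every vertex $u$ and edge $i$ at $u$ it contains $u$ or $(u,i)$.
\end{lemma}
\begin{proof}
Let $J\notin\cL$ be an interval between two of the chosen times. The maximal members of $\cL$ inside $J$ leave a length of at least $K$ uncovered. By the choice of $K$, the excess of $J$ is negative even if nothing is postponed. So only the members of $\cL$ matter, and each of them starts with excess $\delta(L)$.

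Postponing $(u,i)$ lowers by $3^i$ the excess of $V_{u,i'}$ and $E_{i'}$ for $i'\ge i$, and affects no other member. Postponing $u$ removes the excess of every $V_{u,i}$, and affects no other member. The jobs of all edges $i'<i$ have total size $2\sum_{i'<i}3^{i'}<3^i$. Hence the excess of $E_i$ is removed exactly when (i) holds for $i$, and that of $V_{u,i}$ exactly when (ii) holds for $u$ and $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hard}]
Let $I$ be the set of vertices $u$ whose job $u$ is postponed. By Lemma~\ref{gadget}, the cheapest way to complete this choice is to postpone $(u,i)$ whenever $u\notin I$, and one further job for each edge inside $I$. Spread the weight of each job $u$ evenly over the edges at $u$. An edge then pays $3$ if exactly one of its ends is in $I$, and $4$ otherwise. So the total weight is $4m-\mathrm{cut}(I)$.

Let $C\ge m/2$ be the size of a maximum cut. The optimal schedule costs $4m-C$. For $\epsilon<1$, a schedule within a factor $1+\epsilon$ of this never pays $8m$. It therefore yields a set $I$ with
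$$\mathrm{cut}(I)\ge C-\epsilon(4m-C)\ge(1-7\epsilon)C .$$
If $\epsilon<1/119$, then $1-7\epsilon>16/17$.
\end{proof}

\end{document}
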